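\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\usepackage{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\tV}{\widetilde V}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sft}{\mathsf t}
\DeclareMathOperator{\freq}{freq}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{sa}[theorem]{Standing Assumption}
\newtheorem*{claim*}{Claim}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[A hyperbolic free-by-free group with relative property (T)]{A hyperbolic free-by-free group with relative property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

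\begin{abstract}
We construct a hyperbolic group $G=N\rtimes Q$, with $N$ and $Q$ non-abelian free groups of finite rank, so that the pair $(G,N)$ has relative property (T). In particular $G$ has no proper action on a CAT$(0)$ cube complex. Thus a hyperbolic group with a hierarchy need not be virtually special, and quasi-convexity cannot be dropped from Wise's Quasi-convex Hierarchy Theorem or from its generalization by Groves and Manning.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hierarchies are one of the main routes to virtual specialness, in the sense of Haglund and Wise \cite{HaglundWise}. Wise's Quasi-convex Hierarchy Theorem \cite[Theorem 13.3]{WiseBook} says that a hyperbolic group which splits as a finite graph of virtually special groups is virtually special, provided the edge groups are quasi-convex. This result underlies Agol's solution of the Virtual Haken Conjecture \cite{Agol}. Groves and Manning \cite[Theorem D]{GM} extended it from trees to all CAT$(0)$ cube complexes: a hyperbolic group acting cocompactly with quasi-convex, virtually special cell stabilizers is virtually special.

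These theorems leave open whether quasi-convexity is really needed.

\begin{question}\label{q:main}
Let $G$ be a hyperbolic group which splits as a finite graph of hyperbolic groups with virtually special vertex groups. Is $G$ virtually special?
\end{question}

In this form the question is \cite[Question 1.4]{Mj}. As noted there, it is closely related to problems from Wise's ICM address \cite[Problems 13.5 and 13.15]{WiseICM}, which include the case of two hyperbolic free-by-cyclic groups amalgamated along their fibers.

A good deal of evidence points to a positive answer. The fiber of a closed fibered hyperbolic $3$--manifold is not quasi-convex, yet the fundamental group is virtually special \cite{Agol}. Hagen and Wise \cite{HagenWise} cubulated all hyperbolic free-by-cyclic groups, and Dahmani, Krishna and Mutanguha \cite{DKM} all hyperbolic hyperbolic-by-cyclic groups. Mj, with Manning and Sageev, cubulated certain hyperbolic surface-by-free groups \cite{Mj}. Most recently, virtual specialness of all hyperbolic one-relator groups has been announced \cite{OneRel}.

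We show that the answer is negative, even when all vertex and edge groups are free. Recall that a pair $(G,N)$ has \emph{relative property (T)} if every unitary representation of $G$ with almost invariant vectors has a nonzero $N$--invariant vector.

\begin{thmA}\label{t:main}
There is a hyperbolic group $G=N\rtimes Q$, with $N$ and $Q$ non-abelian free groups of finite rank, so that $(G,N)$ has relative property (T).
\end{thmA}

The group $G$ acts cocompactly on a locally finite tree, with every cell stabilizer equal to $N$. Like any semidirect product of finitely generated free groups, it is residually finite, locally indicable and two-dimensional, and has no infinite subgroup with property (T). Nevertheless, it is very far from being cubulated.

\begin{corA}\label{c:cubes}
Let $G=N\rtimes Q$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item\label{i:bounded} Whenever $G$ acts on a CAT$(0)$ cube complex, of finite or infinite dimension, $N$ has bounded orbits.
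\item\label{i:special} $G$ does not have the Haagerup property, and no finite-index subgroup of $G$ embeds in a right-angled Artin group. In particular $G$ is not virtually special.
\item\label{i:codim} $G$ has no quasi-convex codimension--$1$ subgroup.
\item\label{i:fiber} If $G'<G$ has finite index, every homomorphism $G'\to\bZ$ vanishes on $N\cap G'$. In particular $G$ does not virtually algebraically fiber.
\end{enumerate}
\end{corA}

Conclusion \eqref{i:fiber} contrasts with work of Kropholler and Walsh \cite{KW}, who show that many free-by-free groups do virtually algebraically fiber. The next result shows that the theorem of Hagen and Wise fails as soon as the cyclic quotient is replaced by a free group of rank two.

\begin{corA}\label{c:amalgam}
There are hyperbolic, virtually special groups $H_1=N'\rtimes\bZ$ and $H_2=N'\rtimes\bZ$, with $N'$ free of finite rank, so that $H_1*_{N'}H_2=N'\rtimes F_2$ is hyperbolic but has no metrically proper action on a CAT$(0)$ cube complex.
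\end{corA}

The closest earlier examples we know of are the following. Relative property (T) holds for $\bZ^2$ in $\bZ^2\rtimes F_2$ \cite{Burger}, and $\operatorname{Aut}(F_k)$ has property (T) for $k\ge5$ \cite{KNO,KKN}. (Nitsche has since given a computer-free proof for large $k$; see the account in \cite{FSS}.) Farb and Hensel \cite{FarbHensel} showed that, for $k\ge 3$, lifts of automorphisms of $F_k$ have no nonzero finite orbit in the rational homology of a finite normal cover of the rose. None of the groups involved is hyperbolic. Ollivier and Wise \cite{OW} built hyperbolic groups which map onto free groups with Kazhdan kernel, but there the obstruction to cubulation lies in the kernel itself. We use none of these results.

Our group is obtained from a finite combinatorial object which we call a \emph{flip system} (Definition \ref{d:system}). This is a collection of regular graphs on one vertex set, related to each other by permuting the interior vertices of short paths. Such rewirings are homotopy equivalences, so a flip system determines a free-by-free group $N\rtimes Q$. The system is \emph{$\rho$--balanced} (Definition \ref{d:balanced}) if the rewirings are evenly spread and follow a prescribed pattern, up to a random perturbation of size $\rho$. We prove two results about these systems.

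\begin{thmA}\label{t:rigid}
There is a $\rho_0>0$ so that if $G=N\rtimes Q$ is the group of a $\rho$--balanced flip system with $\rho\le\rho_0$, then $(G,N)$ has relative property (T).
\end{thmA}

\begin{thmA}\label{t:exist}
For every sufficiently small $\rho>0$ there is a $\rho$--balanced flip system whose group is hyperbolic.
\end{thmA}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:exist} with $\rho\le\rho_0$, and then Theorem \ref{t:rigid}. The group $N$ is the fundamental group of a finite regular graph of valence greater than two, so it is non-abelian. If $Q$ were cyclic, $G$ would be cubulated by \cite{HagenWise}, which is incompatible with relative property (T) for an infinite subgroup (see Subsection \ref{ss:cors}).
\end{proof}

The prescribed pattern gives rigidity, and the perturbation gives hyperbolicity. They can coexist because $\rho_0$ does not depend on the size of the graphs, while an arbitrarily small perturbation suffices once the girth is large enough.

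The paper is organized as follows. Section \ref{s:systems} introduces flip systems and their groups. Section \ref{s:rigid} proves Theorem \ref{t:rigid}. Section \ref{s:random} studies one random rewiring of a graph of large girth, and Section \ref{s:assemble} assembles many of these to prove Theorem \ref{t:exist}. The last two sections are independent of Section \ref{s:rigid}.

\subsection{Notation and conventions}
The length of an edge path $\alpha$ is $|\alpha|$, and a path is \emph{reduced} if it does not backtrack. A \emph{cycle} is an embedded circle. We regard complex Hilbert spaces as real ones, by taking the real part of the inner product. We write $\bE$ for expectation, and $\sfs=(1\,2)$, $\sft=(2\,3)$ for the standard generators of the symmetric group $S_3$. Throughout the paper we fix
\[ n=10^{18},\qquad r=40,\qquad d=nr,\qquad q=\frac{1}{10^6\,n}, \]
and $\rho$ denotes a number with $0<\rho\le q/d^2$. No attempt has been made to optimize these constants.

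\subsection{Cube complexes and amalgams}\label{ss:cors}
We deduce the two corollaries here.

\begin{proof}[Proof of Corollary \ref{c:cubes}]
Relative property (T) implies that every conditionally negative definite function on $G$ is bounded on $N$ \cite{Jolissaint}. As $N$ is infinite, $G$ does not have the Haagerup property. If $G$ acts on a CAT$(0)$ cube complex with a vertex $o$, the combinatorial distance from $o$ to $\gamma o$ is a conditionally negative definite function of $\gamma$ \cite{NibloRoller}. This proves \eqref{i:bounded}.

An action of a finite-index subgroup $G'$ on a CAT$(0)$ cube complex induces an action of $G$ on a finite power of the complex. Hence $N\cap G'$ has bounded orbits in every such action of $G'$. Applying this to the universal cover of a Salvetti complex finishes the proof of \eqref{i:special}. Applying it to a line shows that every homomorphism $G'\to\bZ$ factors through the non-abelian free group $G'/(N\cap G')$. If the homomorphism is nontrivial, its kernel is therefore not finitely generated. This proves \eqref{i:fiber}.

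Suppose $G$ has a quasi-convex codimension--$1$ subgroup. Sageev's construction gives a cocompact action on a CAT$(0)$ cube complex with no global fixed point. By \cite[Corollary C]{GM}, the fixed set of any infinite subgroup meets only finitely many cells. The fixed set of $N$ is nonempty by \eqref{i:bounded}, and it is $G$--invariant. So $G$ has a bounded orbit, and hence a fixed point. This contradiction proves \eqref{i:codim}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:amalgam}]
Identify $Q$ with a finite-index subgroup of $F_2$, and let $H=G*_QF_2$. Being a retract, $Q$ is quasi-convex in $G$. It is also malnormal. Indeed, if $\gamma\in Q$ and $\nu\in N$ are nontrivial and $\nu\gamma\nu^{-1}\in Q$, then projecting to $Q$ gives $\nu\gamma\nu^{-1}=\gamma$, so that $G$ contains $\bZ^2$. An amalgam of hyperbolic groups over a subgroup which is quasi-convex in both factors and malnormal in one is hyperbolic \cite{BF,KM}. Thus $H$ is hyperbolic.

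The kernel $N'$ of the retraction $H\to F_2$ is a free product of $[F_2:Q]$ conjugates of $N$, so $H=N'\rtimes F_2$ with $N'$ free of finite rank. Let $H_1,H_2$ be the preimages of the two cyclic free factors of $F_2$. They contain no $\bZ^2$, so they are hyperbolic \cite{Brinkmann}, and hence virtually special \cite{HagenWise,Agol}. Since $H$ contains $G$, it has no metrically proper action on a CAT$(0)$ cube complex.
\end{proof}

\section{Flip systems}\label{s:systems}

In this section we define flip systems and their groups, and formulate the two conditions which lead to rigidity and to hyperbolicity.

\subsection{Colored graphs and patches}
Fix a set of $d$ \emph{colors}, partitioned into \emph{classes} $C_1,\ldots,C_n$ of size $r$. A \emph{colored graph} is a graph without loops whose edges are colored so that each vertex meets exactly one edge of each color. We write $ux$ for the neighbor of the vertex $u$ along the edge of color $x$.

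\begin{definition}
Let $x\ne y$ be colors. A \emph{patch} with colors $(x,y)$ is an embedded oriented path $P=(p_0,p_1,p_2,p_3,p_4)$ whose edges have colors $x,y,x,y$, in that order. To \emph{rewire} $P$ by $\sigma\in S_3$ is to delete its four edges and insert the path
\[ P^\sigma=(p_0,p_{\sigma(1)},p_{\sigma(2)},p_{\sigma(3)},p_4), \]
again colored $x,y,x,y$.
\end{definition}

The result is a colored graph, and $(P^\sigma)^\tau=P^{\sigma\tau}$. Rewiring by $\sfs$ or $\sft$ is a colored version of the flip of Mahlmann and Schindelhauer \cite{MS}. Patches are \emph{disjoint} if they have no vertex in common.

Suppose $X'$ is obtained from $X$ by rewiring a family of disjoint patches. Let $\alpha$ be a reduced path, or a cyclically reduced loop, in $X$. Its \emph{transport} $\alpha'$ is obtained by replacing each maximal subpath lying in one of the patches by the subpath of the rewired patch with the same endpoints.

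\begin{lemma}\label{l:transport}
The transport $\alpha'$ is (cyclically) reduced, and $|\alpha|/3\le|\alpha'|\le3|\alpha|$. If $\alpha$ is cut into $k$ paths $\alpha_i$ of length at least $5$, then $|\alpha'|\ge\sum_i|\alpha_i'|-8k$.
\end{lemma}
\begin{proof}
The replaced subpaths have distinct endpoints, and are separated by edges which are not changed. So there is no cancellation. An edge of a patch is replaced by a path of length at most $3$, and the same holds for the inverse rewiring. Each cut point divides at most one replaced subpath, into two parts whose transports have total length at most $8$.
\end{proof}

\subsection{The group of a flip system}

\begin{definition}\label{d:system}
Let $K\ge1$, and let $J$ be the set of triples $(a,b,k)$ with $1\le a<b\le n$ and $1\le k\le K$. A \emph{flip system} consists of:
\begin{enumerate}
\item a finite set $\Theta$ of \emph{states}, and for each $z\in\Theta$ a connected colored graph $X_z$ of girth at least $5$, all on the same finite vertex set $V$;
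\item for each $j\in J$, a right action $(z,\sigma)\mapsto z\cdot_j\sigma$ of $S_3$ on $\Theta$, all of whose orbits have one or six elements; and
\item for each $j$ and $z$, a family $\mc P_j(z)$ of disjoint patches in $X_z$, which is empty if $z$ is fixed by the action with index $j$.
\end{enumerate}
We require that $X_{z\cdot_j\sigma}$ is obtained from $X_z$ by rewiring every patch of $\mc P_j(z)$ by $\sigma$, that $\mc P_j(z\cdot_j\sigma)=\{P^\sigma\mid P\in\mc P_j(z)\}$, and that the actions together are transitive on $\Theta$.
\end{definition}

A \emph{hexagon} is an index $j$ together with a six-element orbit of the corresponding action. Let $\Gamma$ be the connected bipartite graph which joins each hexagon to its six states. Collapsing each patch of $\mc P_j(z)$ to a point gives a graph which depends only on the hexagon. Form a graph of spaces $\mc X$ over $\Gamma$ as follows. The space at a state $z$ is $X_z$, and the space at a hexagon is the collapsed graph. The space of an edge at $z$ is $X_z$, attached by the identity and by the collapse.

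All attaching maps are homotopy equivalences. Therefore $G=\pi_1(\mc X)$ has the form $N\rtimes Q$, where $N\cong\pi_1(X_z)$ and $Q=\pi_1(\Gamma)$. We call $G$ the \emph{group of the flip system}.

Let $T$ be the universal cover of $\Gamma$. The group $G$ acts on $T$ with kernel $N$. The letters $v,w$ always denote vertices of $T$ lying over states. The vertex space of the universal cover $\widetilde{\mc X}$ at $v$ is a colored tree $X_v$.

Each element of $V$ defines a section $\Gamma\to\mc X$. Let $\tV$ be the set of all sections $T\to\widetilde{\mc X}$ which lift one of these. Evaluation at $v$ identifies $\tV$ with the vertex set of $X_v$, so \emph{all the trees $X_v$ have the same vertex set $\tV$}. The group $G$ acts on $\tV$, with $\gamma X_v=X_{\gamma v}$ as colored trees, and $N$ acts freely with quotient $V$. If $v$ and $w$ are adjacent to a common lift of a hexagon, then $X_w$ is obtained from $X_v$ by rewiring all lifts of the corresponding patches.

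\subsection{Balance and flaring}
For $a<b$, the \emph{weight} of a pair of distinct colors is
\[ w_{ab}(x,y)=\begin{cases} q+\rho&\text{if }x\in C_a\text{ and }y\in C_b,\\ \rho&\text{otherwise.}\end{cases} \]
The weight $w_{ab}(P)$ of a patch is that of its pair of colors. Note that
\begin{equation}\label{e:total}
\sum_{x\ne y}w_{ab}(x,y)\le qr^2+\rho d^2\le\frac1{500n}.
\end{equation}
For a patch $P$ of $X_z$, let $\freq_{ab}(z,P)$ be the proportion of $k\in\{1,\ldots,K\}$ for which $P\in\mc P_{(a,b,k)}(z)$.

\begin{definition}\label{d:balanced}
A flip system is \emph{$\rho$--balanced} if there is a set of at most $\rho|\Theta|$ states, called \emph{deficient}, so that for all states $z$, all $a<b$ and all patches $P$ of $X_z$:
\begin{enumerate}
\item $\freq_{ab}(z,P)\le(1+\frac1n)\,w_{ab}(P)$; and
\item $\freq_{ab}(z,P)\ge(1-\frac2n)\,w_{ab}(P)$, unless $z$ is deficient.
\end{enumerate}
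\end{definition}

A \emph{chain} is a sequence of steps $z_t=z_{t-1}\cdot_{j_t}\sigma_t$ with $z_t\ne z_{t-1}$ and $j_t\ne j_{t+1}$. Chains are the projections of geodesics in $T$. A reduced path $\alpha_0$ in $X_{z_0}$ can be transported along a chain, in either direction, to reduced paths $\alpha_t$ in $X_{z_t}$.

\begin{definition}
A flip system \emph{flares} if there are $L$ and $S$ so that
\[ \max\{|\alpha_{-L}|,|\alpha_L|\}\ge2|\alpha_0| \]
for every chain $z_{-L},\ldots,z_L$ and every reduced path $\alpha_0$ in $X_{z_0}$ with $|\alpha_0|\ge S$.
\end{definition}

\begin{proposition}\label{p:BF}
The group of a flip system which flares is hyperbolic.
\end{proposition}
\begin{proof}
We use the Combination Theorem of Bestvina and Feighn \cite{BF}. In our situation, an essential hallway of length $2m$ lies over a geodesic of $T$ with edges $e_{-m},\ldots,e_m$, and has a geodesic rung in each of the corresponding edge spaces. It is $\kappa$--thin if corresponding endpoints of consecutive rungs are within $\kappa$ in the vertex space between them. The theorem says that $G$ is hyperbolic if there is an $m$ with the following property: for each $\kappa$, every $\kappa$--thin essential hallway of length $2m$ whose middle rung is sufficiently long has an end rung at least $3/2$ times as long as its middle rung.

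Take $m=2L$. The edge spaces of $e_{-m},e_0,e_m$ are copies of the trees at the vertices $v_{-L},v_0,v_L$ of a lifted chain. Choose $u,u'\in\tV$ within distance $1$ of the endpoints of the middle rung. The lifted attaching maps are uniform quasi-isometries. Hence the endpoints of every rung are within a constant, depending on $\kappa$ and $L$, of $u$ and $u'$. The geodesics from $u$ to $u'$ in the trees $X_{v_t}$ project to transports of one another. So the property follows from flaring.
\end{proof}

\section{Relative property (T) for balanced systems}\label{s:rigid}

In this section we prove Theorem \ref{t:rigid}. As in Gromov's approach to fixed point theorems \cite{Gromov}, we compare harmonic objects with random walks.

Here is the plan. If relative property (T) fails, each tree $X_v$ carries a harmonic $1$--form of energy one, with values in a Hilbert space. We follow an edge through a rewiring, and ask how much its vector changes. We first slide the ends of the edges of one class for a long time over the rest of the graph. The total change in the form grows like the square root of the distance traveled, whereas the number of edges crossed grows linearly. So the vector on an edge which is crossed hardly changes. We then deduce the same for the edges which slide. But a trip around a hexagon brings certain edges back with their orientation reversed, and this is a contradiction.

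\subsection{Harmonic families}
A \emph{dart} is an oriented edge. The reverse of a dart $h$ is $\bar h$. A sum $\sum_{h\in X_v}$ is taken over one dart from each $N$--orbit, and a sum $\sum_u$ over one vertex from each $N$--orbit in $\tV$.

\begin{definition}
A \emph{harmonic family} consists of vectors $\omega_v(u,u')$ in a Hilbert space, for all $v$ and all $u,u'\in\tV$, with $\omega_v(u,u')+\omega_v(u',u'')=\omega_v(u,u'')$, and satisfying the following conditions. Here $\omega_v(h)=\omega_v(u,u')$ if $h$ is a dart from $u$ to $u'$ in any of the trees.
\begin{enumerate}
\item[(I)] The number $\langle\omega_{\gamma v}(\gamma u_1,\gamma u_2),\omega_{\gamma w}(\gamma u_3,\gamma u_4)\rangle$ is independent of $\gamma\in G$.
\item[(E)] $\sum_{h\in X_v}\|\omega_v(h)\|^2=1$ for every $v$.
\item[(H)] For every $v$ and $u$, the sum of $\omega_v(h)$ over the darts of $X_v$ with origin $u$ is zero.
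\item[(M)] For all $v$ and $w$,
\[ \sum_{h\in X_v}\langle\omega_v(h),\omega_v(h)-\omega_w(h)\rangle+\sum_{h\in X_w}\langle\omega_w(h),\omega_w(h)-\omega_v(h)\rangle\le0. \]
\end{enumerate}
\end{definition}

Since $N$ acts trivially on $T$, condition (I) shows that the sums in (E) and (M) do not depend on the choice of orbit representatives.

\begin{proposition}\label{p:family}
If $(G,N)$ does not have relative property (T), then there is a harmonic family.
\end{proposition}
\begin{proof}
Let $\pi$ be a unitary representation of $G$ on $H$ with almost invariant unit vectors $\xi_k$ and no nonzero $N$--invariant vector. Let $\mc H$ be the Hilbert space of $N$--equivariant maps $f\colon\tV\to H$, with $\|f\|^2=\sum_u\|f(u)\|^2$. Since $N$ is normal, $G$ acts unitarily on $\mc H$ by $(\gamma f)(u)=\pi(\gamma)f(\gamma^{-1}u)$.

Write $df(u,u')=f(u')-f(u)$. Define $(\Delta_vf)(u)=2\sum_x(f(u)-f(ux))$, with neighbors taken in $X_v$. Then
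\[ \langle\Delta_vf,f'\rangle=\sum_{h\in X_v}\langle df(h),df'(h)\rangle\qquad\text{and}\qquad\Delta_{\gamma v}=\gamma\Delta_v\gamma^{-1}. \]
An element of the kernel of $\Delta_v$ is a constant map with $N$--invariant value. So the bounded positive operator $\Delta_v$ is injective.

For $f\in\mc H$ and $s>0$ put $f_{v,s}=(\Delta_v+s)^{-1}f$. Let $\omega^f_v(u,u')$ be the function $s\mapsto df_{v,s}(u,u')$. For every $t>0$ we have $\int_0^\infty t(t+s)^{-2}\,ds=1$. The spectral theorem therefore gives
\begin{equation}\label{e:spectral}
\int_0^\infty\langle\Delta_vf_{v,s},f_{v,s}\rangle\,ds=\|f\|^2
\quad\text{and}\quad
\int_0^\infty\|\Delta_vf_{v,s}\|^2\,ds=\langle\Delta_vf,f\rangle.
\end{equation}
By the first identity, $f\mapsto\omega_v^f(u,u')$ is a bounded linear map to $L^2((0,\infty);H)$, and $\omega^f$ satisfies (E) when $\|f\|=1$. Since $\Delta_vf_{v,s}=f-sf_{v,s}$, we have
\[ \langle\Delta_vf_{v,s}-\Delta_wf_{w,s},\,f_{v,s}-f_{w,s}\rangle=-s\|f_{v,s}-f_{w,s}\|^2\le0. \]
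Integrating over $s$ shows that $\omega^f$ satisfies (M). Moreover
\begin{equation}\label{e:equiv}
\omega^{\gamma f}_{\gamma v}(\gamma u,\gamma u')=\pi(\gamma)\,\omega^f_v(u,u').
\end{equation}

Let $f^k\in\mc H$ take the value $|V|^{-1/2}\xi_k$ on a fixed set of orbit representatives. Then $\|f^k\|=1$, and $f^k(u)-|V|^{-1/2}\xi_k\to0$ for each $u\in\tV$. It follows that $\|\gamma f^k-f^k\|\to0$ and $\langle\Delta_vf^k,f^k\rangle\to0$ for all $\gamma$ and $v$.

Let $\omega_v(u,u')$ be the class of the bounded sequence $\omega_v^{f^k}(u,u')$ in an ultrapower of $L^2((0,\infty);H)$. Additivity, (E) and (M) pass to the limit. Condition (H) follows from the second identity in \eqref{e:spectral}, and (I) follows from \eqref{e:equiv}.
\end{proof}

\begin{sa}
For the rest of this section the flip system is $\rho$--balanced, and $\omega$ is a harmonic family. We write $o(1)$ for a quantity bounded in absolute value by a function of $\rho$ alone which tends to zero with $\rho$.
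\end{sa}

By Proposition \ref{p:family}, it suffices to reach a contradiction when $\rho$ is small.

\subsection{Flips and the random walk}
Let $e=\{u,u'\}$ be an edge, and let $x$ be a color other than that of $e$. The \emph{flip} $(e,x)$ slides the end at $u$ of an edge of color $x$ along $e$ to $u'$, and the end at $u'$ of the other such edge to $u$. We call $e$ the \emph{axis} of the flip. Rewiring a patch with colors $(x,y)$ by $\sfs$ is the flip $(\{p_1,p_2\},x)$. Rewiring it by $\sft$ is the flip $(\{p_2,p_3\},y)$.

A flip induces a bijection from old darts to new darts which preserves colors and commutes with reversal. The darts of color $x$ with origins $u$ and $u'$ exchange origins, and we say that these two darts \emph{move}. Every other dart keeps its origin.

For $j=(a,b,k)$, call $z\mapsto z\cdot_j\sfs$ an \emph{$a$--move} and $z\mapsto z\cdot_j\sft$ a \emph{$b$--move}. For each $a$ there are $(n-1)K$ such $a$--moves, counted according to their indices. Each is an involution of $\Theta$, and performs a family of flips in disjoint patches. Given $a$, a flip $(e,x)$ is \emph{regular} if $x\in C_a$ and the color of $e$ is not in $C_a$. Otherwise it is \emph{stray}. Put
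\[ \lambda=\frac{2q}{n-1},\qquad\theta=2r\lambda. \]

\begin{lemma}\label{l:prob}
Apply a uniformly random $a$--move to a state $z$.
\begin{enumerate}
\item A given stray flip is performed with probability at most $3\rho$.
\item A given regular flip is performed with probability at most $(1+\frac2n)\lambda$. If $z$ is not deficient, the probability is at least $(1-\frac2n)\lambda$.
\item A given edge is an axis with probability at most $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e$ have color $y$, and fix $b\ne a$. The $a$--moves whose index involves $a$ and $b$ perform $(e,x)$ exactly when they rewire one of two specific patches, corresponding to the two orientations of $e$. These patches meet, so they are never rewired together. Whether $a<b$ or $b<a$, each has weight $q+\rho$ if $x\in C_a$ and $y\in C_b$, and weight $\rho$ otherwise. Averaged over $b$, the total weight is $\lambda+2\rho$ for a regular flip and $2\rho$ for a stray one. Since $\rho\le\lambda/4n$, Definition \ref{d:balanced} gives (1) and (2). For (3), note that $r(1+\frac2n)\lambda+3\rho d\le\theta$.
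\end{proof}

Let $m=\lceil10^{-6}/\theta\rceil$ and $\tau=m\theta$, so that $10^{-6}\le\tau\le2\cdot10^{-6}$. These numbers do not depend on $\rho$.

Choose $a\in\{1,\ldots,n\}$ and $z_0\in\Theta$ uniformly and independently. Apply $m$ independent uniformly random $a$--moves to obtain states $z_0,\ldots,z_m$. Lift this walk to vertices $v_0,\ldots,v_m$ of $T$, starting at a lift of $z_0$ fixed in advance, and staying put when a move fixes the state. Abbreviate $X_{v_i}$ to $X_i$ and $\omega_{v_i}$ to $\omega_i$.

A dart $h=h_0$ of $X_0$ is carried by the flips to darts $h_i$ of $X_i$. Let $u_i(h)$ be the origin of $h_i$, and define
\[ \psi_i(h)=\omega_i(h_i),\qquad D(i,i')=\sum_h\|\psi_i(h)-\psi_{i'}(h)\|^2. \]
Here and below $\sum_h$ means $\sum_{h\in X_0}$. Let $A_i$ be the set of $h$ for which $h_{i-1}$, or equivalently $h_i$, lies on an axis of the $i$th step.

By (I), inner products between the vectors attached to a walk do not depend on its lift. The moves are involutions, so the walk is stationary and reversible. Hence expectations of such quantities are unchanged by shifting or reversing time. We use this repeatedly.

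\begin{lemma}\label{l:mono}
For $0\le t\le m$,
\[ \bE D(0,t)\le4\,\bE\sum_h\langle\psi_0(h),\omega_t(u_0(h),u_t(h))\rangle
=4\,\bE\sum_h\langle\psi_t(h),\omega_0(u_t(h),u_0(h))\rangle. \]
\end{lemma}
\begin{proof}
For $i\in\{0,t\}$ put $\delta_i(h)=\omega_i(u_0(h),u_t(h))$. By additivity,
\[ \omega_t(h_0)=\psi_t(h)+\delta_t(h)-\delta_t(\bar h),\qquad\omega_0(h_t)=\psi_0(h)-\delta_0(h)+\delta_0(\bar h). \]
Substitute these into (M) for the pair $v_0,v_t$. Since $\psi_i(\bar h)=-\psi_i(h)$, the result is
\[ D(0,t)\le2\sum_h\langle\psi_0(h),\delta_t(h)\rangle+2\sum_h\langle\psi_t(h),-\delta_0(h)\rangle. \]
Time reversal exchanges the two sums, so they have the same expectation.
\end{proof}

\subsection{Darts move diffusively}
The origin of a dart with color in $C_a$ performs something close to a lazy random walk. By harmonicity, the integral of $\omega_0$ along its trajectory is close to a martingale.

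\begin{lemma}\label{l:diffuse}
For $0\le t\le m$,
\[ \Bigl(\bE\sum_h\|\omega_0(u_0(h),u_t(h))\|^2\Bigr)^{1/2}\le2\sqrt\tau+o(1). \]
\end{lemma}
\begin{proof}
Each edge of a rewired patch is a path of at most three old edges, and each old edge is used by at most four of these paths. Therefore
\begin{equation}\label{e:crude}
\sum_{h\in X_i}\|\omega_0(h)\|^2\le12^m\qquad(0\le i\le m).
\end{equation}
For $y\notin C_a$ let $\eta_i(u,y)=\omega_0(u,uy)$, with the neighbor $uy$ taken in $X_i$. Write $\|\eta_i\|^2=\sum_u\sum_{y\notin C_a}\|\eta_i(u,y)\|^2$, so that $\|\eta_0\|\le1$.

\begin{claim*}
$\bE\|\eta_i-\eta_0\|^2=o(1)$ for $0\le i\le m$.
\end{claim*}
Indeed, $uy$ changes at step $i$ only if one of at most $2d$ stray flips is performed. Given the earlier steps, this has probability at most $6d\rho$. If it happens, the old and new neighbors lie in a patch of $X_{i-1}$ containing $u$. The squared change in $\eta(u,y)$ is then at most four times the sum of $\|\omega_0\|^2$ over the darts of $X_{i-1}$ in the ball of radius $4$ about $u$. Summing over $u$ and $y$ and using \eqref{e:crude} gives $\bE\|\eta_i-\eta_{i-1}\|^2=o(1)$. The claim follows, since $m$ is fixed.

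For a random function $\zeta$ on darts, put $\|\zeta\|_*^2=\bE\sum_h\|\zeta(h)\|^2$. Write
\[ \omega_0(u_{i-1}(h),u_i(h))=\zeta_i(h)+\zeta_i'(h), \]
where $\zeta_i$ is the contribution of regular flips and $\zeta_i'$ that of stray flips. By Lemma \ref{l:prob}, \eqref{e:crude} and the claim,
\[ \|\zeta_i'\|_*^2\le3\rho d\,12^m=o(1),\qquad\|\zeta_i\|_*^2\le\theta\,\bE\|\eta_{i-1}\|^2\le\theta+o(1). \]

Let $b_i(h)$ be the expectation of $\zeta_i(h)$ given $a$, $z_0$ and the first $i-1$ moves. It vanishes unless the color of $h$ is in $C_a$. In that case, with $u=u_{i-1}(h)$,
\[ b_i(h)=\lambda\sum_{y\notin C_a}(1+\epsilon_y)\,\eta_{i-1}(u,y). \]
Here $|\epsilon_y|\le1$ always, and $|\epsilon_y|\le2/n$ unless $z_{i-1}$ is deficient. The state $z_{i-1}$ is deficient with probability at most $\rho$. So at a cost of $o(1)$ in the norm $\|\cdot\|_*$ we may discard that event and replace $\eta_{i-1}$ by $\eta_0$. By (H), what remains is
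\[ -\lambda\sum_{y\in C_a}\omega_0(u,uy)+\lambda\sum_{y\notin C_a}\epsilon_y\,\omega_0(u,uy), \]
with neighbors taken in $X_0$. By Cauchy--Schwarz its squared norm is at most $\lambda^2(r+4d/n^2)\sum_y\|\omega_0(u,uy)\|^2$. Each vertex is the origin of exactly $r$ darts of $X_{i-1}$ with color in $C_a$. Summing over $h$ and using (E), we get a total of at most $2r^2\lambda^2\le\theta^2$. Hence $\|b_i\|_*\le\theta+o(1)$.

The martingale differences $\zeta_i-b_i$ are orthogonal, and $\|\zeta_i-b_i\|_*\le\|\zeta_i\|_*$. Thus the quantity in the statement is at most $\sqrt{m\theta}+m\theta+o(1)\le2\sqrt\tau+o(1)$.
\end{proof}

\begin{proposition}\label{p:total}
For $0\le i\le i'\le m$ we have $\bE D(i,i')\le8\sqrt{\tau/n}+o(1)$.
\end{proposition}
\begin{proof}
By stationarity we may take $i=0$ and $i'=t$. Use the last expression in Lemma \ref{l:mono}, and apply Cauchy--Schwarz separately to the darts with color in $C_a$ and to the others.

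The state $z_t$ is independent of $a$. So by (E), the expected sum of $\|\psi_t(h)\|^2$ over the darts with color in $C_a$ is $1/n$. By Lemma \ref{l:diffuse}, these darts contribute at most $8\sqrt{\tau/n}+o(1)$. The other darts are moved only by stray flips. As $\|\zeta'_i\|_*=o(1)$, they contribute $o(1)$.
\end{proof}

\subsection{The vectors on the axes hardly change}
Put
\[ R=\bE\sum_{h\in A_1}\|\psi_0(h)-\psi_1(h)\|^2. \]
The obvious bound for $R$ is of the order of $\theta$. We improve it by conditioning both forward and backward in time, a device familiar from the study of Markov type \cite{NPSS}.

\begin{proposition}\label{p:axis}
If $\rho$ is small enough, then $R\le10^{-4}\theta$.
\end{proposition}
\begin{proof}
Let $\kappa=8\sqrt{\tau/n}+o(1)$ be the bound from Proposition \ref{p:total}. Omitting the argument $h$, stationarity gives
\begin{align*}
mR&=\sum_{i=1}^m\bE\sum_{h\in A_i}\|\psi_{i-1}-\psi_i\|^2\\
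&\le3\sum_{i=1}^m\bE\sum_{h\in A_i}\Bigl(\|\psi_0-\psi_{i-1}\|^2+\|\psi_i-\psi_m\|^2+\|\psi_0-\psi_m\|^2\Bigr).
\end{align*}
Given the walk up to time $i-1$, a dart lies in $A_i$ with probability at most $\theta$. Hence
\[ \bE\sum_{h\in A_i}\|\psi_0-\psi_{i-1}\|^2\le\theta\,\bE D(0,i-1)\le\theta\kappa. \]
Reversing time gives the same bound for the second term.

For the third term, let $\nu(h)$ be the number of $i$ with $h\in A_i$. Since $\nu\le1+\binom\nu2$,
\[ \sum_h\nu(h)\|\psi_0-\psi_m\|^2\le D(0,m)+2\sum_h\binom{\nu(h)}2\bigl(\|\psi_0\|^2+\|\psi_m\|^2\bigr). \]
Given $a$ and $z_0$, the expectation of $\binom{\nu(h)}2$ is at most $\binom m2\theta^2\le\tau^2/2$. By (E), we get $\bE\sum_h\binom{\nu(h)}2\|\psi_0\|^2\le\tau^2/2$. By time reversal the same holds with $\psi_m$ in place of $\psi_0$.

Altogether $mR\le3(2\tau\kappa+\kappa+2\tau^2)\le9\kappa+6\tau^2$. Dividing by $\tau=m\theta$,
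\[ \frac R\theta\le\frac{72}{\sqrt{\tau n}}+6\tau+o(1)\le84\cdot10^{-6}+o(1).\qedhere \]
\end{proof}

We can now control all the darts during one step.

\begin{proposition}\label{p:onestep}
If $\rho$ is small enough, then $\bE D(0,1)\le\theta/20$.
\end{proposition}
\begin{proof}
If $h$ moves in the first step, let $h'$ be the dart from $u_0(h)$ to $u_1(h)$. The map $h\mapsto h'$ is a bijection from the moving darts to $A_1$, and the step does not change the endpoints of $h'$. So Lemma \ref{l:mono} gives
\begin{equation}\label{e:onestep}
\frac14\bE D(0,1)\le\bE\sum_{h\text{ moves}}\langle\psi_0(h),\psi_1(h')-\psi_0(h')\rangle+\bE\sum_{h\text{ moves}}\langle\psi_0(h),\psi_0(h')\rangle.
\end{equation}
Condition on $z_0$ but not on $a$, and let $p(u,x,y)$ be the probability that the flip $(\{u,uy\},x)$ is performed. The color $x$ lies in $C_a$ with probability $1/n$. By Lemma \ref{l:prob}, a given dart therefore moves with probability at most $\frac dn(1+\frac2n)\lambda+3\rho d\le\theta$. By Cauchy--Schwarz, (E) and Proposition \ref{p:axis}, the first term on the right of \eqref{e:onestep} is at most $\sqrt{\theta R}\le\theta/100$.

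The second term is the expectation of
\[ \sum_u\sum_{x\ne y}p(u,x,y)\,\langle\omega_0(u,ux),\omega_0(u,uy)\rangle. \]
Deficient states contribute $o(1)$, as do stray flips. What remains is a sum over pairs $x,y$ in different classes, with coefficients $\frac\lambda n(1+\epsilon)$, where $|\epsilon|\le2/n$. By (H), the sum of $\langle\omega_0(u,ux),\omega_0(u,uy)\rangle$ over these pairs equals
\[ -\sum_{b=1}^n\Bigl\|\sum_{x\in C_b}\omega_0(u,ux)\Bigr\|^2\le0. \]
The errors $\epsilon$ contribute at most
\[ \frac{2\lambda}{n^2}\sum_u\Bigl(\sum_x\|\omega_0(u,ux)\|\Bigr)^2\le\frac{2\lambda d}{n^2}=\frac\theta n. \]
Hence $\bE D(0,1)\le\theta/25+4\theta/n+o(1)$.
\end{proof}

\subsection{Going around a hexagon}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $\rho$ be small enough for Proposition \ref{p:onestep}. Choose $z\in\Theta$ and $j\in J$ uniformly and independently. Starting at a lift of $z$, apply the moves $\sfs,\sft,\sfs,\sft,\sfs,\sft$ with index $j$. Since $(\sfs\sft)^3=1$, and the walk stays among the neighbors of one lifted hexagon (or does not move at all), it returns to its starting vertex in $T$. Define vectors $\psi'_0(h),\ldots,\psi'_6(h)$ for this walk as we defined the $\psi_i(h)$.

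Number the edges of a patch from $1$ to $4$. Under rewiring by $\sfs$ or $\sft$, each edge is carried to the edge of the new patch with the same number. Under $\sfs$, the direction of edge $2$ relative to the patch is reversed, and the other directions are preserved. Under $\sft$, only edge $3$ is reversed. Each of $\sfs$ and $\sft$ is applied three times. So if $h$ lies on edge $2$ or $3$ of a lift of a patch in $\mc P_j(z)$, it returns as $\bar h$, and $\psi'_6(h)=-\psi'_0(h)$. These darts form the disjoint union of the sets $A^{\sfs}$ and $A^{\sft}$ of darts on the axes of the two moves at $z$. Therefore
\begin{equation}\label{e:hexagon}
4\sum_{h\in A^{\sfs}\sqcup A^{\sft}}\|\psi'_0(h)\|^2\le\sum_h\|\psi'_0(h)-\psi'_6(h)\|^2\le6\sum_{i=1}^6\sum_h\|\psi'_{i-1}(h)-\psi'_i(h)\|^2.
\end{equation}

Choosing $j$ uniformly and then one of $\sfs,\sft$ with equal probability is the same as choosing $a$ uniformly and then a uniform $a$--move. Also, each of the six steps starts at a uniform state, independent of $j$. Taking expectations in \eqref{e:hexagon}, we find
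\[ 8\,\bE\sum_{h\in A_1}\|\psi_0(h)\|^2\le36\,\bE D(0,1)\le\frac95\theta. \]
On the other hand, by Lemma \ref{l:prob} and (E),
\[ \bE\sum_{h\in A_1}\|\psi_0(h)\|^2\ge(1-\rho)\,\frac{n-1}n\Bigl(1-\frac2n\Bigr)r\lambda\ge\frac\theta4. \]
This is a contradiction. So there is no harmonic family, and $(G,N)$ has relative property (T) by Proposition \ref{p:family}.
\end{proof}

\section{Random rewiring at large girth}\label{s:random}

We now turn to Theorem \ref{t:exist}. In this section we define a random action of $S_3$ on the set of colored graphs of large girth. We show that it rewires each patch with approximately the prescribed probability, and that it is very likely to lengthen any given long path.

\begin{sa}
In this section and the next, $\rho$ is fixed and $g$ is a sufficiently large multiple of $4$. Constants may depend on $\rho$, but not on $g$.
\end{sa}

\subsection{Graphs of large girth}
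The free product of $d$ groups of order two acts faithfully on $\bZ^d$ by its Tits representation. An element of length at most $g$ has matrix entries of absolute value at most $(2d)^g$. So the Cayley graph of the image modulo $(2d)^g+2$ is a colored graph of girth greater than $g$. Take $(2d)^{30g}$ disjoint copies of this graph, and let $M$ be the total number of vertices. There is a constant $C_0\ge\log d$ so that
\[ (2d)^{30g}\le M\le e^{C_0g}. \]
Let $\Omega$ be the set of all colored graphs on $\{1,\ldots,M\}$, connected or not, with girth greater than $g$. It is nonempty. Call $X\in\Omega$ \emph{sparse} if every connected subgraph with at most $20g$ edges contains at most one cycle.

\begin{lemma}\label{l:sparse}
The proportion of graphs in $\Omega$ which are sparse tends to $1$ as $g\to\infty$.
\end{lemma}
\begin{proof}
This is a standard switching argument; compare \cite{Wormald}. Let $A$ be a set of at most $20g$ colored edges, and let $e=\{u,u'\}\in A$ have color $x$. Suppose $X\in\Omega$ contains $A$. There are at least $M/2$ vertices $p$ at distance more than $g+2$ from $u$ whose edge $\{p,p'\}$ of color $x$ is not in $A$. For such a $p$, replace these two edges by $\{u,p\}$ and $\{u',p'\}$.

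A cycle through a new edge contains a path of old edges which either joins $\{u,u'\}$ to $\{p,p'\}$, or joins $u$ to $u'$ while avoiding $e$. Such a path has length at least $g$, so the new graph is in $\Omega$. It contains $A\setminus\{e\}$, and it determines $X$ and $p$. By induction, the proportion of graphs in $\Omega$ which contain $A$ is at most $(2/M)^{|A|}$.

A graph which is not sparse contains a subdivided theta graph, dumbbell or figure eight, with $k\le20g$ edges and $k-1$ vertices. There are at most $3k^3d^kM^{k-1}$ possibilities for this colored subgraph. So the proportion of such graphs is at most $\sum_{k\le20g}3k^3(2d)^k/M$, which tends to zero.
\end{proof}

\subsection{Ensuring the girth is preserved}
Fix $a<b$. A \emph{random marking of type $(a,b)$} assigns to each vertex, independently, the mark $(x,y)$ with probability $w_{ab}(x,y)$, and otherwise no mark. This makes sense by \eqref{e:total}.

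Fix a marking, and let $X\in\Omega$. A vertex with mark $(x,y)$ is the initial vertex of a unique patch with colors $(x,y)$, which we call \emph{marked}. A marked patch is \emph{active} if it is disjoint from all other marked patches. For each pair of colors, at most $25$ patches meet a given patch $P$. So \eqref{e:total} gives
\begin{equation}\label{e:active}
\Bigl(1-\frac1{20n}\Bigr)w_{ab}(P)\le\Pr(P\text{ is active})\le w_{ab}(P).
\end{equation}
Let $X^\sigma$ be obtained by rewiring all active patches by $\sigma$. This graph may have short cycles, so we must leave some active patches alone.

Let $Y$ be obtained from $X$ by collapsing each active patch to a point. Rewiring some of the active patches does not change the vertex set of any marked patch. It therefore changes neither which marks give active patches, nor the graph $Y$.

\begin{definition}
A \emph{cluster} is a component of the union of all cycles of length at most $g$ in $Y$. A cluster is \emph{rejected} if, for some $\sigma\in S_3$, its preimage in $X^\sigma$ contains a cycle of length at most $g$. An active patch is \emph{live} if its image in $Y$ is not in a rejected cluster. Let $X*\sigma$ be obtained from $X$ by rewiring all live patches by $\sigma$.
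\end{definition}

\begin{lemma}\label{l:action}
For each marking, $(X,\sigma)\mapsto X*\sigma$ is a right action of $S_3$ on $\Omega$. The live patches of $X*\sigma$ are the $P^\sigma$, where $P$ is a live patch of $X$.
\end{lemma}
\begin{proof}
A cycle of length at most $g$ in $X*\sigma$ would map to a nontrivial closed path in $Y$ with no repeated edge. This path is a connected union of cycles of length at most $g$, so it lies in a single cluster. If the cluster is rejected, its preimage in $X*\sigma$ is a subgraph of $X$. If not, its preimage is the same as its preimage in $X^\sigma$. Neither contains such a cycle, so $X*\sigma\in\Omega$.

The graphs $X$ and $X*\sigma$ have the same clusters. The preimage of a cluster in $(X*\sigma)^\tau$ is its preimage in $X^\tau$ if the cluster is rejected for $X$, and its preimage in $X^{\sigma\tau}$ otherwise. So the same clusters are rejected for $X$ and for $X*\sigma$. Both assertions follow.
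\end{proof}

\subsection{Ensuring paths are lengthened}
A path can be shortened only by a patch which follows it around a turn. Many more patches share just one edge with it.

\begin{lemma}\label{l:lengthen}
There is a constant $c_1>0$ with the following property. Let $X\in\Omega$ and $\sigma\ne1$, and let $\alpha$ be a reduced path or a cycle in $X$ with $|\alpha|\ge g$. Except with probability at most $|\alpha|e^{-c_1g}$, the transport of $\alpha$ to $X^\sigma$ has length at least $(1+\rho)|\alpha|$.
\end{lemma}
\begin{proof}
Cut $\alpha$ into paths with lengths in $[g/4,g/2)$. Let $\beta$ be one of these, of length $\ell$. Since $\rho\ell\ge8$ for large $g$, Lemma \ref{l:transport} reduces us to showing that $\beta$ gains at least $2\rho\ell$ in length, except with probability $e^{-c_1g}$.

Because of the girth, $\beta$ is embedded and meets each patch in a connected set. The gain in length is the sum, over the active patches $P$, of the gain $\Delta(P)\in[-3,3]$ produced by rewiring $P$ alone. Let $\ell'$ be the number of turns of $\beta$ with one color in $C_a$ and the other in $C_b$.

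If $\Delta(P)<0$, then $P$ contains a turn of $\beta$. A turn with colors $x,y$ lies in three patches with colors $(x,y)$ and three with colors $(y,x)$. So these patches have total weight at most $3q\ell'+6\rho\ell$.

Suppose $\sigma(1)\ne1$. If the first edge of $P$ lies on $\beta$ and the second does not, then $\Delta(P)\ge1$. An edge of $\beta$ of color $x$, oriented along $\beta$, begins such a patch with colors $(x,y)$ for every $y$ other than $x$ and the color of the next edge of $\beta$. At least $\ell'/2$ edges of $\beta$ have color in $C_a$. So the patches with $\Delta(P)\ge1$ have total weight at least
\[ (r-1)q\ell'/2+(d-2)\rho\ell. \]
If $\sigma(1)=1$, then $\sigma(3)\ne3$. We get the same bound using the last edge of $P$ and the class $C_b$.

By \eqref{e:active}, and since $r=40$, the expected gain is at least
\[ \tfrac12\bigl((r-1)q\ell'/2+(d-2)\rho\ell\bigr)-9q\ell'-18\rho\ell\ge3\rho\ell. \]
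The gain depends only on the marks at the at most $(\ell+1)d^9$ vertices within distance $8$ of $\beta$. Changing one mark changes the gain by at most a constant depending on $d$. By the bounded differences inequality \cite{McDiarmid}, the probability that the gain is less than $2\rho\ell$ is at most $e^{-c_1g}$, for some constant $c_1>0$.
\end{proof}

For sparse graphs, rejection is so rare that it does not affect these estimates.

\begin{proposition}\label{p:move}
There is a constant $c>0$ so that the following hold for every sparse $X\in\Omega$ and a random marking of type $(a,b)$.
\begin{enumerate}
\item\label{i:live} A patch $P$ is live with probability between $(1-\frac1{2n})w_{ab}(P)$ and $w_{ab}(P)$.
\item\label{i:long} Let $\sigma\ne1$, and let $\alpha$ be a reduced path with $|\alpha|\ge g$. Except with probability at most $|\alpha|e^{-cg}$, the transport of $\alpha$ to $X*\sigma$ has length at least $(1+\rho)|\alpha|$.
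\end{enumerate}
\end{proposition}
\begin{proof}
The preimage in $X$ of a cycle of length at most $g$ in $Y$ has at most $5g$ edges. Since $X$ is sparse, distinct cycles of this kind are disjoint. Thus each cluster is a cycle, and its preimage in $X$ contains a unique cycle $\gamma$, with $g<|\gamma|\le5g$. If the cluster is rejected, the transport of $\gamma$ to some $X^\sigma$ with $\sigma\ne1$ has length at most $g$. For a given $\gamma$, this has probability at most $25ge^{-c_1g}$ by Lemma \ref{l:lengthen}.

Fix a vertex $u$. If $u$ lies in an active patch which is not live, the corresponding cycle $\gamma$ passes within distance $4$ of $u$. By sparseness, at most one cycle of length at most $5g$ does so. Hence $u$ lies in an active patch which is not live with probability at most $25ge^{-c_1g}$.

Since $w_{ab}(P)\ge\rho$, this and \eqref{e:active} give \eqref{i:live} for large $g$. If every active patch meeting $\alpha$ is live, then $\alpha$ has the same transport to $X*\sigma$ as to $X^\sigma$. So Lemma \ref{l:lengthen} gives \eqref{i:long}, with $c=c_1/2$.
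\end{proof}

\section{Balanced systems which flare}\label{s:assemble}

In this section we prove Theorem \ref{t:exist}. We combine many independent copies of the action from Section \ref{s:random}, show that almost all states behave well, and discard the others.

Choose an integer $F\ge6C_0/c$, and put $\Lambda=3^F$. Then choose an integer $L>2\Lambda F$ so that
\begin{equation}\label{e:L}
(1+\rho)^{L-2\Lambda F}\,3^{-2\Lambda F}\ge6.
\end{equation}
None of these numbers depends on $g$. Put $K=g^2$, and let $J$ be as in Definition \ref{d:system}.

\subsection{Good states}
Take a copy $B_j$ of $S_3$ for each $j\in J$, and write $\sigma^{(j)}$ for the copy of $\sigma$ in $B_j$. The free product of the $B_j$ is residually finite. Let $B$ be a finite quotient in which no nontrivial element of syllable length at most $2L+1$ dies.

For each $j=(a,b,k)$ and each coset $\beta B_j$ in $B$, choose a random marking of type $(a,b)$, all independently. Define actions of $S_3$ on $\Theta_0=\Omega\times B$ by
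\[ (X,\beta)\cdot_j\sigma=(X*\sigma,\ \beta\sigma^{(j)}), \]
where $X*\sigma$ is computed with the marking attached to $j$ and $\beta B_j$. For $z=(X,\beta)$ put $X_z=X$, and let $\mc P_j(z)$ be the set of live patches for that marking. All orbits have six elements. By Lemma \ref{l:action}, these data satisfy Definition \ref{d:system}, except possibly for transitivity and the connectedness of the graphs. Chains, transport and frequencies make sense as before.

By the choice of $B$, the steps of a chain of length at most $2L$ use distinct markings. Which markings they use depends only on $\beta$ and on the sequence $(j_t,\sigma_t)$.

Let $z_0,z_1,\ldots$ be a chain, and let $\alpha_0$ be a nontrivial reduced path in $X_{z_0}$. Call step $t$ \emph{slow} if $X_{z_{t-1}}$ is sparse, $|\alpha_{t-1}|\ge g$, and $|\alpha_t|<(1+\rho)|\alpha_{t-1}|$.

\begin{definition}
A state $z\in\Theta_0$ is \emph{good} if:
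\begin{enumerate}
\item[(G1)] $X_z$ is sparse;
\item[(G2)] $|\freq_{ab}(z,P)-w_{ab}(P)|\le w_{ab}(P)/n$ for all $a<b$ and all patches $P$; and
\item[(G3)] for every chain of length at most $2L$ starting at $z$, and every reduced path $\alpha_0$ in $X_z$ with $1\le|\alpha_0|\le2\Lambda g$, fewer than $F\lceil|\alpha_0|/g\rceil$ steps are slow.
\end{enumerate}
Otherwise $z$ is \emph{bad}.
\end{definition}

\begin{lemma}\label{l:good}
The expected proportion of bad states tends to zero as $g\to\infty$.
\end{lemma}
\begin{proof}
By Lemma \ref{l:sparse}, it suffices to fix $z$ with $X_z$ sparse, and to bound uniformly the probability that (G2) or (G3) fails.

The number $\freq_{ab}(z,P)$ is an average of $g^2$ independent indicator variables, whose mean is estimated in Proposition \ref{p:move}.\eqref{i:live}. By Hoeffding's inequality, it differs from its mean by more than $\rho/2n$ with probability at most $2\exp(-\rho^2g^2/2n^2)$. There are at most $n^2d^2e^{C_0g}$ choices of $a$, $b$ and $P$. So the probability that (G2) fails tends to zero.

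Now fix a sequence $(j_t,\sigma_t)$ and a path $\alpha_0$ as in (G3), and put $i=\lceil|\alpha_0|/g\rceil$. The markings used in the first $t-1$ steps determine $X_{z_{t-1}}$ and $\alpha_{t-1}$, and the marking used in step $t$ is independent of them. By Lemma \ref{l:transport} and Proposition \ref{p:move}.\eqref{i:long}, the conditional probability that step $t$ is slow is at most
\[ 3^{2L}\cdot2\Lambda g\,e^{-cg}\le e^{-cg/2}. \]
So the probability of at least $Fi$ slow steps is at most $2^{2L}e^{-cFig/2}\le2^{2L}e^{-3C_0ig}$.

For each $i\le2\Lambda$ there are at most $gMd^{ig}\le ge^{2C_0ig}$ choices of $\alpha_0$. There are at most $2L(5|J|)^{2L}$ sequences $(j_t,\sigma_t)$, which is polynomial in $g$. So the probability that (G3) fails also tends to zero.
\end{proof}

\subsection{Flaring along good chains}

\begin{proposition}\label{p:flare}
Let $z_{-L},\ldots,z_L$ be a chain of good states, and let $\alpha_0$ be a reduced path in $X_{z_0}$ with $|\alpha_0|\ge\Lambda g$. Then $\max\{|\alpha_{-L}|,|\alpha_L|\}\ge2|\alpha_0|$.
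\end{proposition}
\begin{proof}
We first treat paths of moderate length.

\begin{claim*}
If $\Lambda g\le|\alpha_0|<2\Lambda g$, then $\max\{|\alpha_{-L}|,|\alpha_L|\}\ge6|\alpha_0|$.
\end{claim*}

Suppose there are times $t_-<0<t_+$ at which the transported path is shorter than $g$, and take $t_+$ minimal. Apply (G3) to the state $z_{t_-}$ and the path $\alpha_{t_-}$. It shows that fewer than $F$ of the steps $1,\ldots,t_+$ are slow. Each of these steps starts with a path of length at least $g$. So those which are not slow do not decrease the length, and the slow ones divide it by at most $3$. Thus $|\alpha_{t_+}|\ge3^{-F}\Lambda g=g$, a contradiction.

After reversing the chain if necessary, we therefore have $|\alpha_t|\ge g$ for $0\le t\le L$. By (G3) at $z_0$, fewer than $2\Lambda F$ of these steps are slow. The claim now follows from \eqref{e:L}.

In general, cut $\alpha_0$ into $k\le|\alpha_0|/\Lambda g$ pieces with lengths in $[\Lambda g,2\Lambda g)$. After reversing the chain if necessary, we may assume that the pieces which grow sixfold at time $L$ have total length at least $|\alpha_0|/2$. So the transports of the pieces have total length at least $3|\alpha_0|$.

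The first $L$ steps induce a $3^L$--bi-Lipschitz bijection between the vertex sets of the universal covers of the components containing $\alpha_0$ and $\alpha_L$. By the stability of quasi-geodesics in trees, there is a constant $C_1$, depending only on $L$, with the following property: if $u$ lies on the geodesic $[u',u'']$ in the first tree, then it lies within $C_1$ of $[u',u'']$ in the second. Adding the pieces one at a time, we lose at most $2C_1$ in length each time. For $g\ge2C_1$ we conclude that
\[ |\alpha_L|\ge3|\alpha_0|-2C_1k\ge2|\alpha_0|.\qedhere \]
\end{proof}

\subsection{Discarding the bad states}

\begin{proof}[Proof of Theorem \ref{t:exist}]
By Lemma \ref{l:good}, we can choose $g$ and the markings so that the sets $\Theta_{\rm good}$ and $\Theta_{\rm bad}$ of good and bad states satisfy
\[ |\Theta_{\rm bad}|\le\frac{\rho^2}{5n^3}\,|\Theta_{\rm good}|. \]
Define new actions on $\Theta_{\rm good}$ as follows. If the orbit of a good state $z$ under the action with index $j$ contains a bad state, declare $z$ to be fixed by that action, and $\mc P_j(z)$ to be empty. Otherwise change nothing.

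Let $\delta(z)$ be the number of indices $j$ for which we have made a change at $z$. Then
\[ \sum_z\delta(z)\le5|J|\,|\Theta_{\rm bad}|\le5n^2K\,|\Theta_{\rm bad}|. \]
Call $z$ deficient if $\delta(z)>\rho K/n$. There are at most $\rho|\Theta_{\rm good}|$ deficient states. No frequency has increased. At a state which is not deficient, each frequency has decreased by at most $\rho/n\le w_{ab}(P)/n$. So the inequalities of Definition \ref{d:balanced} follow from (G2).

Partition $\Theta_{\rm good}$ into orbits under all the new actions together. Some orbit $\Theta$ has at most $\rho|\Theta|$ deficient states. Rewiring does not change the vertex sets of the components of a graph. So we may choose a set $V$ which is the vertex set of a component of $X_z$ for every $z\in\Theta$, and restrict all graphs and families of patches to $V$.

The result is a $\rho$--balanced flip system. Its chains are chains of good states in $\Theta_0$, so it flares by Proposition \ref{p:flare}. Its group is hyperbolic by Proposition \ref{p:BF}.
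\end{proof}

\subsection{On generalizations of Theorem \ref{t:main}}
The proof of Theorem \ref{t:rigid} uses the fact that the end of an edge can slide along a graph in any direction. Such slides do not respect a ribbon structure, so our argument does not settle the case of surface-by-free groups \cite[Question 1.1]{Mj}.

\begin{question}
Is there a hyperbolic surface-by-free group in which the surface group has relative property (T)?
\end{question}

Our examples are not explicit, and the ranks of $N$ and $Q$ are enormous. We also do not know whether they are linear.

\begin{question}
Is every hyperbolic free-by-free group linear?
\end{question}

\end{document}
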